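\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb, mathtools, enumitem}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sc}{\mathrm{Sc}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fs}{\mathfrak s}
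\newcommand{\ft}{\mathfrak t}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\inner}[1]{\langle #1\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Scalar-mean comparison with critical singular sets]{A scalar-mean curvature comparison theorem with critical singular sets and vanishing Euler characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a scalar-mean curvature comparison theorem for spin maps defined on incomplete $n$-manifolds whose singular set has vanishing content in codimension $3-2/n$. This size condition is sharp, and no asymptotic form is imposed on the metric or on the map. The target may have any compact symmetric space as a factor, whatever its Euler characteristic. The same construction shows that every compact symmetric space is area-extremal, which answers Gromov's question on bi-invariant metrics.
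\end{abstract}
\maketitle

\section{Introduction}
Llarull \cite{Ll} proved that the round sphere cannot be enlarged without lowering its scalar curvature somewhere. Goette--Semmelmann \cite{GS} extended this to closed manifolds with nonnegative curvature operator and nonzero Euler characteristic, and Lott \cite{Lo} added a convex boundary and its mean curvature. Jovanovic--Wang \cite[Theorem 1.1]{JW} then allowed iterated conical singularities of codimension at least three. Their map has to preserve the strata and the cone structures. They also need either $\chi(\partial M)\neq0$ for the target $M$, or isometric boundaries.

Both restrictions have been studied in related problems. For singular metrics, Llarull's theorem is known with isolated cone points \cite{CHSS,Sch}, and for $L^\infty$-metrics with a simplicial singular set of codimension three \cite{WWX}. The exponent $3-2/n$ appears in \cite{WWX}, in the positive mass theorem of Khuri--Wang--Wang \cite{KWW} for $L^\infty$-metrics, and in the obstruction theorem of Bi--Zhu \cite{BZ} for Ahlfors regular spaces with a Poincar\'e inequality. In those results the codimension is strictly larger than $3-2/n$. The last two need no spin condition.

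When the Euler characteristic vanishes, comparison theorems are available for convex hypersurfaces \cite{LSW}. Lockman--Zeidler \cite{LZ} and Frenck--Schick--Sch\"onlinner \cite{FSS} treat their products, the latter also with a factor of nonzero Euler characteristic. The results of \cite{GS,Li} on symmetric spaces $G/K$ require $\rk G-\rk K\le1$. Gromov conjectured that all compact symmetric spaces carry area-extremal metrics, and asked whether bi-invariant metrics on compact Lie groups are extremal; see \cite{Gr,GS,SD}. Sun--Dai \cite{SD} proved the latter among left-invariant competitors.

In this paper we weaken both restrictions. Let $X$ be a Riemannian $n$-manifold with compact metric completion $\overline X$, and put $\Sigma=\overline X\setminus X$. Our only hypothesis on $\Sigma$ is a volume bound, called \emph{negligibility} (Definition \ref{def:neg}). It holds in each of these cases:
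\begin{itemize}
\item the $r$-neighborhood of $\Sigma$ has volume $o(r^{3-2/n})$ along some sequence $r\to0$;
\item the metric is $L^\infty$ and $\mathcal H^{n-3+2/n}(\Sigma)=0$;
\item the singularities are iterated conical of codimension at least three.
\end{itemize}
Let $\cN$ be the class of closed connected oriented manifolds finitely covered by a Riemannian product of
\begin{itemize}
\item flat tori and simply connected compact symmetric spaces,
\item closed convex hypersurfaces of Euclidean spaces,
\item closed oriented manifolds with nonnegative curvature operator and $\chi\ne0$.
\end{itemize}
It contains the point and every oriented compact symmetric space. A map $F\colon X\to M$ is \emph{spin} if $F^*w_2(M)=w_2(X)$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $(X,\hat g)$ and $(M,g)$ be connected oriented Riemannian manifolds with boundary, of dimension $n\ge3$. Suppose that $\partial X$ is compact and that $X$ has negligible singularities. Suppose that $M$, which may be incomplete, has nonnegative curvature operator and nonnegative second fundamental form. Let $F\colon X\to M$ be a smooth spin map restricting to $F_\partial\colon\partial X\to\partial M$. Assume that a component $Y$ of $\partial X$ is mapped with nonzero degree onto a component $Z$ of $\partial M$, and that one of the following holds:
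\begin{enumerate}[label=\textup{(\roman*)}]
\item $X$ and $M$ are spin, and $F\colon Y\to Z$ is an isometry preserving the induced spin structures.
\item $\chi(Z)\neq0$.
\item $M=N\times W$ with $N\in\cN$, and $Z=N\times Z'$, where either $\chi(Z')\ne0$ or $W$ is a compact convex Euclidean domain.
\end{enumerate}
If
\begin{equation}\label{eq:hyp}
\Sc_{\hat g}\ge\norm{\wedge^2dF}\,F^*\Sc_g\qquad\text{and}\qquad H_{\hat g}\ge\norm{dF_\partial}\,F_\partial^*H_g,
\end{equation}
then both inequalities are equalities. Moreover:
\begin{enumerate}[label=\textup{(\Roman*)}]
\item If $\Ric_g>0$ and $\Sc_{\hat g}\ge\norm{dF}^2F^*\Sc_g$, then $F^*g=a^2\hat g$ for a constant $a>0$. If in addition $F$ is proper, it is a covering map.
\item If $g$ is flat, then $\hat g$ is Ricci flat.
\end{enumerate}
\end{theorem}

Cases (i) and (ii), applied to the regular parts, contain \cite[Theorem 1.1]{JW}. Here we read that theorem as its proof does: the regular parts are connected, and coinciding boundaries are identified by $F$ as spin manifolds. Theorem \ref{thm:main} does not ask that $F$ extend to $\Sigma$ or have bounded derivative, and it replaces $\norm{dF}^2$ by the smaller quantity $\norm{\wedge^2dF}$. Case (iii) includes convex Euclidean domains of every dimension. The volume condition is optimal: $o(r^{3-2/n})$ cannot be replaced by $\varepsilon r^{3-2/n}$ for any $\varepsilon>0$ (Proposition \ref{prop:sharp}).

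There are two problems to solve.
\begin{enumerate}[label=(\alph*)]
\item \emph{Analysis near $\Sigma$.} We have no model operator and no Sobolev or Hardy inequality. We add a Callias-type potential, as in Cecchini--Zeidler \cite{CZ}, and use it as an absorbing term. A flux identity bounds the spinor on the support of the potential. The refined Kato inequality \cite{CGH} then shows that the limiting harmonic spinor is bounded.
\item \emph{A nonzero index.} We take from \cite{JW} the idea that an index is needed only on the boundary; compare also \cite{Ba}. As in \cite{LSW,LZ,FSS}, we use families of connections. The new point is a family on $G/K$ with $\rk G-\rk K$ parameters. It is modeled on the generators of K-theory found by Hodgkin \cite{Ho} and Minami \cite{Mi}, and each of its members satisfies the sharp curvature bound. For rank difference one, compare \cite{Go}.
\end{enumerate}

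The solution of (b) also applies to closed manifolds.

\begin{theorem}\label{thm:closed}
Let $(N,g)\in\cN$. Let $(X,\hat g)$ be closed, connected and oriented of the same dimension $n$, and let $F\colon X\to N$ be a smooth spin map of nonzero degree. If $\Sc_{\hat g}\ge\norm{\wedge^2dF}F^*\Sc_g$, then equality holds. If $n\ge3$, $\Ric_g>0$ and $\Sc_{\hat g}\ge\norm{dF}^2F^*\Sc_g$, then $F$ is a Riemannian covering after a constant rescaling of $\hat g$.
\end{theorem}

In particular, all compact symmetric spaces are area-extremal. We do not remove the topological hypothesis for every target with nonnegative curvature operator. General metrics on odd-dimensional spheres are not covered; see Remark \ref{rem:open}.

Section \ref{sec:setup} contains the definitions and the pointwise estimates. Sections \ref{sec:parallel} and \ref{sec:families} solve (a) and (b). Theorem \ref{thm:main} is proved in Section \ref{sec:proof}. Section \ref{sec:appl} treats closed manifolds and sharpness.

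\section{Manifolds with negligible singularities}\label{sec:setup}
\subsection{Geometric setup}
Throughout, $X$ is a connected Riemannian manifold of dimension $n\ge3$ with compact boundary, and
\[
p=3-\frac2n,\qquad q=p-1=\frac{2(n-1)}n,\qquad s=\frac{n-2}{n-1}.
\]
For $A\subset\Sigma$ put $U_r(A)=\{x\in X:d(x,A)<r\}$.

\begin{definition}\label{def:neg}
$X$ has \emph{negligible singularities} if $\overline X$ is compact and, for every $\delta>0$, there are finitely many sets $\Sigma_i$ with union $\Sigma$ and radii $0<r_i<\delta$ such that
\[
\sum_i r_i^{-p}\vol U_{r_i}(\Sigma_i)<\delta .
\]
\end{definition}

Let us check the three examples from the introduction. For the first, use a single set $\Sigma_1=\Sigma$.

For the second, let $X$ be the complement of a compact interior set $\Sigma$ in a compact manifold, with a metric uniformly equivalent to a smooth one. Since $\mathcal H^{n-1}(\Sigma)=0$, deleting $\Sigma$ does not change distances in the smooth metric. So $\overline X$ is bi-Lipschitz to the given manifold. Now cover $\Sigma$ by balls with $\sum r_i^{n-p}$ small.

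For the third, a neighborhood of a singular point is bi-Lipschitz to the product of a ball and a cone over a link of dimension $l\ge2$. If the link is smooth, then $\vol U_r(\Sigma)=O(r^{l+1})$ there. Otherwise $l\ge3$, and induction on the depth bounds this volume by $C\int_0^1 t^l\min\{1,(r/t)^3\}\,dt=O(r^3)$.

For a Lipschitz function $f\ge0$, put $e(f)=\min\{|\nabla f|,\,|\nabla f|^2/f^2\}$ where $f>0$, and $e(f)=0$ elsewhere.

\begin{lemma}\label{lem:cutoff}
Suppose that $X$ has negligible singularities and $\Sigma\ne\emptyset$. Let $Q\supset\partial X$ be a compact subset of $X$, and let $\delta>0$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item There is a compactly supported Lipschitz function $\chi\colon X\to[0,1]$ with $\chi=1$ on $Q$ and $\int|\nabla\chi|^2<\delta$.
\item There are a compact connected smooth domain $\Omega\supset Q$, with $\partial\Omega=\partial X\sqcup\partial'\Omega$ and $\partial'\Omega\neq\emptyset$, and a Lipschitz function $f\ge0$ on $\Omega$, such that
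\[
f=0\text{ on }Q,\qquad f\ge2|H_{\partial'\Omega}|\text{ on }\partial'\Omega,\qquad\int_{\{f>0\}}e(f)^qf^{1-q}<\delta .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Take a cover as in Definition \ref{def:neg} with $r_i<\min\{1,d(Q,\Sigma)\}$, and put $t_i=d(\cdot,\Sigma_i)/r_i$. The set $Q'=\{t_i\ge\frac12\text{ for all }i\}$ is closed in $\overline X$ and misses $\Sigma$, so it is a compact subset of $X$. For (a), take $\chi=\min_i\min\{1,(2t_i-1)_+\}$ and use $r_i^{-2}\le r_i^{-p}$.

For (b), choose $\Omega$ to be a neighborhood of $Q'$. Define
\[
\gamma(t)=\Big(\frac{1-t}{2t-1}\Big)^8\quad\text{for }\tfrac12<t<1,
\]
with $\gamma=\infty$ for $t\le\frac12$ and $\gamma=0$ for $t\ge1$. Put $f=\max_ir_i^{-1}\min\{\gamma(t_i),L\}$. Then $f\ge L$ on $\partial'\Omega$, so the boundary condition holds for large $L$.

At almost every point where $e(f)\neq0$ there is an $i$ with $\frac12<t_i<1$, $f=r_i^{-1}\gamma(t_i)$ and $|\nabla f|\le r_i^{-2}|\gamma'(t_i)|$. At such a point
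\[
e(f)^qf^{1-q}\le r_i^{-p}\sup_{1/2<t<1}\min\{|\gamma'|,|\gamma'|^2/\gamma^2\}^q\,\gamma^{1-q}.
\]
The expression under the supremum is $O((1-t)^{8-q})$ near $1$ and $O((2t-1)^{6q-8})$ near $\frac12$. It is bounded because $\frac43\le q<2$. Integrating proves (b).
\end{proof}

\subsection{Dirac operator estimates}
All connections are unitary. Let $\cS$ be a Dirac bundle on $X$, with $c(v)^2=-|v|^2$ and $D^2=\nabla^*\nabla+\cK$. On a boundary component, let $\nu$ be the outer unit normal and $H=\dive\nu$. Put
\[
\nabla^\partial_v=\nabla_v-\tfrac12c(\nu)c(\nabla_v\nu),\qquad D^\partial=\sum_{a=1}^{n-1}c(\nu)c(e_a)\nabla^\partial_{e_a}.
\]
The operator $D^\partial$ is formally self-adjoint and anticommutes with $c(\nu)$, and
\begin{equation}\label{eq:normal}
\nabla_\nu\psi=-c(\nu)D\psi+D^\partial\psi-\tfrac12H\psi .
\end{equation}

We handle spin maps as in \cite{GS}. Local spin lifts of the transition functions of $TM$ satisfy the cocycle condition up to a sign cocycle representing $w_2(M)$. A \emph{spinorial bundle} on $M$ is a system of local Hermitian bundles whose transition maps have this same defect. The spinor bundle $S_M$ is an example, and on a spin manifold spinorial bundles are ordinary bundles. Connections and Chern characters are defined as usual. If $F$ is a spin map and $E$ is spinorial, then $S_X\otimes F^*E$ is a genuine Dirac bundle, and the usual index formula applies to it \cite[Chapter 4]{BGV}.

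Suppose that the curvature operator $\cR$ and the second fundamental form $\II$ of $M$ are nonnegative. At each point we can write
\[
\cR=\sum_a\alpha_a\otimes\alpha_a,\qquad\II=\sum_b\beta_b\otimes\beta_b
\]
with $2$-forms $\alpha_a$ and $1$-forms $\beta_b$. Then $\sum|\alpha_a|^2=\Sc_g/2$ and $\sum|\beta_b|^2=H_g$. The Bianchi identity reads $\sum\alpha_a\wedge\alpha_a=0$.

\begin{definition}
A connection $\nabla^E$ on a spinorial bundle $E$ is \emph{admissible} if at each point its curvature is $\sum\alpha_a\otimes T_a$, with skew-Hermitian $T_a$ such that
\[
-\sum T_a^2\le\Sc_g/8 .
\]
Given such a connection, a connection $\nabla'$ on $E|_{\partial M}$ is an \emph{admissible boundary connection} if at each point $\nabla^E-\nabla'=\sum\beta_b\otimes T'_b$, with skew-Hermitian $T_b'$ such that $-\sum (T'_b)^2\le H_g/4$.
\end{definition}

Any two decompositions of $\cR$, or of $\II$, are related by a matrix of norm at most one. So the definition does not depend on the decomposition. The choice $\nabla'=\nabla^E$ is always allowed, and we make it on boundary components where no other choice is specified.

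The spinor bundle $S_M$ is admissible, with $T_a=-\frac12c(\alpha_a)$ and $-\sum T_a^2=\Sc_g/8$. Its connection $\nabla^\partial$ is an admissible boundary connection, with $T'_b=\frac12c(\nu)c(\beta_b)$. The estimates of \cite{GS,Lo} take the following form.

\begin{lemma}\label{lem:estimate}
Let $F\colon X\to M$ be a spin map, let $(E,\nabla^E,\nabla')$ be admissible, and put $\cS=S_X\otimes F^*E$. Choose orthonormal frames with $F_*e_i=\mu_i\bar e_i$ and $\mu_i\ge0$, and put $\Lambda=\sum_{i<j}\mu_i^2\mu_j^2\sec(\bar e_i,\bar e_j)$. Then
\begin{equation}\label{eq:K}
4\cK\ge\Sc_{\hat g}-(2\Lambda F^*\Sc_g)^{1/2}\ge\Sc_{\hat g}-\norm{\wedge^2dF}F^*\Sc_g .
\end{equation}
Replacing $\nabla^E$ by $\nabla'$ changes $D^\partial$ into $D^\partial+b$. Here $b$ is Hermitian, anticommutes with $c(\nu)$, and satisfies $|b|\le\frac12\norm{dF_\partial}F_\partial^*H_g$.
\end{lemma}
\begin{proof}
We have $\cK=\frac14\Sc_{\hat g}+\sum c(F^*\alpha_a)\otimes T_a$. The Bianchi identity gives
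\[
-\sum c(F^*\alpha_a)^2=\sum|F^*\alpha_a|^2=\Lambda\le\tfrac12\norm{\wedge^2dF}^2F^*\Sc_g .
\]
By the Cauchy--Schwarz inequality, $|\sum\inner{c(F^*\alpha_a)\psi,T_a\psi}|\le(\Lambda F^*\Sc_g/8)^{1/2}|\psi|^2$. This proves \eqref{eq:K}. The same argument applies to $b=-\sum c(\nu)c(F_\partial^*\beta_k)\otimes T'_k$.
\end{proof}

\section{Existence of parallel sections}\label{sec:parallel}
This section proves the following statement about arbitrary Dirac bundles.

\begin{theorem}\label{thm:parallel}
Suppose that $X$ has negligible singularities and $\Sigma\neq\emptyset$. Let $\cS$ be a Dirac bundle on $X$ with $\cK\ge0$. Let $b$ be a smooth Hermitian endomorphism of $\cS|_{\partial X}$ that anticommutes with $c(\nu)$ and satisfies $b+H/2\ge0$. If $\cA=D^\partial+b$ has nonzero kernel, then there is a nonzero parallel section $\psi$ with $\cK\psi=0$ on $X$ and $(b+H/2)\psi=0$ on $\partial X$.
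\end{theorem}

\subsection{A boundary value problem with absorption}
Split $L^2(\partial X,\cS)=V_-\oplus V_0\oplus V_+$ according to the sign of the eigenvalues of $\cA$. The Hermitian involution $J=ic(\nu)$ exchanges $V_-$ and $V_+$, and it splits $V_0$ into eigenspaces $V_0^\pm$. After replacing $i$ by $-i$ throughout if necessary, we have $V_0^+\ne0$.

\begin{lemma}\label{lem:solve}
Let $\Omega$ and $f$ be as in Lemma \ref{lem:cutoff}, with $Q$ a neighborhood of $\partial X$. There is $\psi\in H^2(\Omega,\cS)$ such that
\[
D\psi=-if\psi,\qquad0\ne\psi|_{\partial X}\in V_-\oplus V_0,\qquad J\psi=-\psi\text{ on }\partial'\Omega .
\]
It satisfies $2\int_\Omega f|\psi|^2\le\int_{\partial X}|\psi|^2$.
\end{lemma}
\begin{proof}
Define a real vector field $j$ by $\inner{j,v}=\inner{ic(v)\psi,\psi}$. Then $|j|\le|\psi|^2$ and $\dive j=2\re\inner{iD\psi,\psi}$. Hence a solution of $D\psi=\mp if\psi$ satisfies
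\begin{equation}\label{eq:flux}
\pm2\int_\Omega f|\psi|^2=\int_{\partial\Omega}\inner{J\psi,\psi}.
\end{equation}
Let $B_\pm$ be the condition that $\psi|_{\partial X}\in V_-\oplus V_0^\pm$ and $J\psi=\pm\psi$ on $\partial'\Omega$. On $\partial X$ this is a finite-dimensional modification of the Atiyah--Patodi--Singer condition. On $\partial'\Omega$ it is the local condition given by an involution anticommuting with $D^\partial$. Such conditions are elliptic and regular of all orders \cite{BB}. So $D+if$ with $B_-$ is Fredholm, and its adjoint is $D-if$ with $B_+$.

Let $\psi$ lie in the kernel of either operator. Since $JV_-=V_+$, the two sides of \eqref{eq:flux} have opposite signs. Thus $f\psi=0$ and $\psi|_{\partial'\Omega}=0$, and so $D\psi=0$. By \eqref{eq:normal},
\[
\int_\Omega|\nabla\psi|^2+\inner{\cK\psi,\psi}=\int_{\partial X}\inner{\cA\psi,\psi}-\inner{(b+H/2)\psi,\psi}\le0 .
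\]
So $\psi$ is parallel, and it vanishes because it vanishes on $\partial'\Omega$. Therefore $D+if$ with $B_-$ is invertible.

Extend a nonzero element of $V_0^+$ to a smooth section supported near $\partial X$. Correct it by a section satisfying $B_-$ to obtain a solution $\psi$. Since $f\psi\in H^1$, we have $\psi\in H^2$. The last assertion follows from \eqref{eq:flux}.
\end{proof}

\subsection{The critical power of the norm}
\begin{lemma}\label{lem:kato}
Let $\psi$ be given by Lemma \ref{lem:solve}, with $\Omega$ and $f$ chosen for the data $Q$ and $\delta$. Put $u=|\psi|^s$. Then $u$ is subharmonic in the interior of $Q$. Let $\zeta\colon X\to[0,1]$ be smooth, zero near $\partial X$, and equal to $1$ outside a compact subset of the interior of $Q$. Let $\varphi$ be a $C^2$ function supported in the interior of $Q$, with $0\le\varphi\le\zeta$. Then
\begin{equation}\label{eq:mass}
\int u\,\Delta\varphi\le\int u\,\Delta\zeta+n^2\delta^{1/q}\Big(\int_{\partial X}|\psi|^2\Big)^{s/2}.
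\end{equation}
\end{lemma}
\begin{proof}
Put $P_v\psi=\nabla_v\psi+\frac1nc(v)D\psi$. Then $|\nabla\psi|^2=|P\psi|^2+\frac1nf^2|\psi|^2$. Since $\sum c(e_k)P_{e_k}\psi=0$, we have $|P_v\psi|^2\le\frac{n-1}n|P\psi|^2$ for unit vectors $v$. The vector field $\eta$ dual to $v\mapsto\re\inner{P_v\psi,\psi}$ therefore satisfies
\begin{equation}\label{eq:kato}
\eta=\tfrac12\nabla|\psi|^2-\tfrac1nfj,\qquad|\eta|^2\le\tfrac{n-1}n|P\psi|^2|\psi|^2 .
\end{equation}
From $D^2\psi=-ic(\nabla f)\psi-f^2\psi$ and $\dive j=2f|\psi|^2$ we obtain
\begin{align*}
\tfrac12\Delta|\psi|^2&=|P\psi|^2+\inner{\cK\psi,\psi}+\tfrac{n+1}nf^2|\psi|^2+\inner{j,\nabla f},\\
\dive(fj)&=2f^2|\psi|^2+\inner{j,\nabla f}.
\end{align*}
The field $\Xi_0=\frac12\nabla|\psi|^2-\frac2nfj=\eta-\frac1nfj$ thus satisfies
\[
\dive\Xi_0=|P\psi|^2+\inner{\cK\psi,\psi}+\tfrac{n-3}nf^2|\psi|^2+\tfrac{n-2}n\inner{j,\nabla f}.
\]

For $\tau>0$ put $w=(|\psi|^2+\tau)^{1/2}$ and $\Xi=w^{s-2}\Xi_0$. This field is in $W^{1,1}$ because $\psi\in H^2$. We have $s-2=-\frac n{n-1}$ and $w\nabla w=\eta+\frac1nfj$, so
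\[
\dive\Xi=w^{s-2}\Big(\dive\Xi_0-\frac n{n-1}\cdot\frac{|\eta|^2-f^2|j|^2/n^2}{w^2}\Big).
\]
By \eqref{eq:kato}, the term containing $|\eta|^2$ is absorbed by $|P\psi|^2$. With $x=|j|/w^2\in[0,1]$, this leaves
\begin{equation}\label{eq:div}
\dive\Xi\ge w^s\Big(\frac{f^2x^2}{n(n-1)}-|\nabla f|x\Big)\ge-n^2e(f)\,w^s
\end{equation}
almost everywhere. In the interior of $Q$ we have $s\Xi=\nabla w^s$. Hence $w^s$ is subharmonic there, and so is its limit $u$ as $\tau\to0$.

On $\partial'\Omega$ we have $J\psi=-\psi$. Therefore $\inner{j,\nu}=-|\psi|^2$, $\inner{D^\partial\psi,\psi}=0$ and $-c(\nu)D\psi=-f\psi$. By \eqref{eq:normal},
\[
\inner{\Xi_0,\nu}=-\big(\tfrac{n-2}nf+\tfrac12H\big)|\psi|^2\le0 .
\]
It follows that $\int_\Omega\dive(\zeta\Xi)\le0$, that is, $s\int\zeta\dive\Xi\le\int w^s\Delta\zeta$. Also $s\int\varphi\dive\Xi=\int w^s\Delta\varphi$. Subtract, apply \eqref{eq:div} with the weight $\zeta-\varphi\in[0,1]$, and let $\tau\to0$. This gives
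\[
\int u\,\Delta\varphi\le\int u\,\Delta\zeta+n^2\int e(f)\,u .
\]
Finally, $\frac s2+\frac1q=1$ and $\frac{sq}2=q-1$. H\"older's inequality gives
\[
\int e(f)\,u\le\Big(\int f|\psi|^2\Big)^{s/2}\Big(\int_{\{f>0\}}e(f)^qf^{1-q}\Big)^{1/q},
\]
and Lemmas \ref{lem:cutoff} and \ref{lem:solve} finish the proof.
\end{proof}

\subsection{Passage to the limit}
\begin{proof}[Proof of Theorem \ref{thm:parallel}]
Fix compact collars $C'\subset C$ of $\partial X$, with $C'$ strictly thinner. Fix $\zeta$ as in Lemma \ref{lem:kato} with $\zeta=1$ outside $C'$. Take an exhaustion $Q_k\supset C$ of $X$ and numbers $\delta_k\to0$. Let $\psi_k$ be the corresponding solutions, normalized by $\int_C|\psi_k|^2=1$, and put $u_k=|\psi_k|^s$. Elliptic estimates for the boundary condition $V_-\oplus V_0$ bound $\psi_k$ in every $C^m$-norm on each strictly thinner collar. In particular, the last term of \eqref{eq:mass} tends to zero.

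\textbf{Step 1: convergence.} Fix a nonzero smooth function $\phi\ge0$ supported in a ball inside $C\setminus C'$. Let $U\Subset X\setminus C'$ be a connected smooth domain containing this ball. Solve $-\Delta h+h=\phi$ on $U$ with $h=0$ on $\partial U$. Then $h>0$ in $U$. The function $h^3$, extended by zero, is $C^2$ and satisfies $\Delta h^3\ge3h^3-3h^2\phi$.

Applying \eqref{eq:mass} to a small multiple of $h^3$ shows that $\int u_kh^3$ is bounded for large $k$. Such domains $U$ exhaust $X\setminus C'$, so $u_k$ is bounded in $L^1_{\rm loc}$. Being subharmonic, $u_k$ is locally uniformly bounded. A subsequence of $\psi_k$ therefore converges smoothly on compact sets to a section $\psi$ with
\[
D\psi=0,\qquad\psi|_{\partial X}\in V_-\oplus V_0,\qquad\int_C|\psi|^2=1 .
\]
The function $u=|\psi|^s$ is continuous and subharmonic. So it lies in $H^1_{\rm loc}$ in the interior, and $m=\Delta u$ is a nonnegative measure. Pass to the limit in \eqref{eq:mass} and let $\varphi$ increase to $\zeta$. We obtain
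\begin{equation}\label{eq:noflux}
\int\zeta\,dm\le\int u\,\Delta\zeta=-\int\inner{\nabla u,\nabla\zeta}.
\end{equation}

\textbf{Step 2: boundedness.} Fix $a>\max_Cu$. Let $\chi$ run through cutoffs from Lemma \ref{lem:cutoff}(a) which equal $1$ on $Q_k$ and satisfy $\norm{\nabla\chi}_{L^2}\to0$. We use the identity $\int\varphi\,dm=-\int\inner{\nabla u,\nabla\varphi}$, valid for continuous $\varphi\in H^1$ compactly supported in the interior.

First take $\varphi=\zeta\chi^2(2a-u)_+$. With $I_\chi=\int_{\{u<2a\}}\zeta\chi^2|\nabla u|^2$, we find
\[
I_\chi\le2a\int\zeta\,dm+2a\int|\nabla u||\nabla\zeta|+4aI_\chi^{1/2}\norm{\nabla\chi}_{L^2}.
\]
Hence $I=\int_{\{u<2a\}}\zeta|\nabla u|^2$ is finite.

Next take $\varphi=\zeta\chi\theta$ with $\theta=\min\{1,(2-u/a)_+\}$. Since $\theta=\chi=1$ on $C$,
\[
\frac1a\int_{\{a<u<2a\}}\chi|\nabla u|^2=\int\varphi\,dm+\int\inner{\nabla u,\nabla\zeta}+\int\theta\inner{\nabla u,\nabla\chi}.
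\]
By \eqref{eq:noflux}, the first two terms on the right have nonpositive sum. The third is at most $I^{1/2}\norm{\nabla\chi}_{L^2}\to0$. So $\nabla\theta=0$ almost everywhere. As $X$ is connected, $\theta\equiv1$, which means that $u\le a$.

\textbf{Step 3: the Bochner formula.} Multiply $\frac12\Delta|\psi|^2=|\nabla\psi|^2+\inner{\cK\psi,\psi}$ by $\chi^2$ and integrate. Using \eqref{eq:normal} and $\int_{\partial X}\inner{\cA\psi,\psi}\le0$, we get
\[
\int\chi^2\Big(\tfrac12|\nabla\psi|^2+\inner{\cK\psi,\psi}\Big)+\int_{\partial X}\inner{(b+H/2)\psi,\psi}\le2\sup|\psi|^2\int|\nabla\chi|^2 .
\]
The right side tends to zero, and each term on the left is nonnegative.
\end{proof}

\section{Families of admissible connections}\label{sec:families}
\subsection{An index criterion}
Let $Z$ be closed, connected and oriented. A \emph{family} on $Z$ is a spinorial bundle $\mathbf E$ with connection over $Z\times T^r$, for some $r\ge0$. Its \emph{members} are the restrictions to the slices $Z\times\{t\}$. Its \emph{class} is $\int_{T^r}\ch\mathbf E\in H^*(Z;\mathbb C)$.

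\begin{definition}
A collection $\mathcal C$ of spinorial bundles with connection \emph{detects} $Z$ if some linear combination of classes of families, all of whose members are in $\mathcal C$ up to isomorphism, is a nonzero element of $H^{\dim Z}(Z;\mathbb C)$.
\end{definition}

\begin{lemma}\label{lem:kernel}
Suppose that $\mathcal C$ detects $Z$. Let $Y$ be closed and oriented with $\dim Y=\dim Z$, and let $F\colon Y\to Z$ be a spin map of nonzero degree. Then the Dirac operator on $S_Y\otimes F^*E$ has nonzero kernel for some $E\in\mathcal C$.
\end{lemma}
\begin{proof}
The linear combination lies in top degree, so only the constant term of $\hat A(Y)$ pairs with its pullback. Hence one of the families satisfies
\[
\int_{Y\times T^r}\hat A(Y)\ch\big((F\times\mathrm{id})^*\mathbf E\big)\neq0 .
\]
So $Y\times T^r$ has even dimension, and its twisted Dirac operator has nonzero index.

Stretch $T^r$ by a factor $L$. The operator becomes $D_1+L^{-1}D_2$, where $D_1$ differentiates along $Y$ and $D_2$ along $T^r$. The anticommutator of $D_1$ and $D_2$ is a bounded curvature term. On each slice, $D_1$ is a sum of copies, up to sign, of the Dirac operator of the corresponding member. If all of these were invertible, they would be uniformly so, and $D_1+L^{-1}D_2$ would be invertible for large $L$.
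\end{proof}

\begin{theorem}\label{thm:symmetric}
Every simply connected compact symmetric space is detected by its admissible connections.
\end{theorem}

We prove this in the next subsection. Granting it, we obtain all the families that we need.

\begin{proposition}\label{prop:detect}
\begin{enumerate}[label=\textup{(\alph*)}]
\item Every $N\in\cN$ is detected by its admissible connections.
\item In cases \textup{(ii)} and \textup{(iii)} of Theorem \ref{thm:main}, $Z$ is detected by direct summands of admissible boundary connections of $M$.
\end{enumerate}
\end{proposition}
\begin{proof}
If $\chi(N)\ne0$, use $S_N^\pm$. The difference of their Chern characters is the Euler class, up to sign. If $\chi(Z)\neq0$, use $S_Z^\pm$, which are summands of $(S_M|_Z,\nabla^\partial)$. On a flat torus, use the family of all flat line bundles.

Let $Z$ bound a convex domain $W\subset\R^k$. If $k$ is odd, then $\chi(Z)\neq0$. If $k$ is even, we use the path of \cite{LSW}. Let $\Delta^\pm$ be the half-spin modules of $\R^k$, and put $v=c(\nu)\colon\Delta^+\to\Delta^-$. Consider
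\[
\nabla^t=d+t\,v^{-1}dv=d-t\,c(\nu)c(\II\,\cdot),\qquad0\le t\le1,
\]
on $Z\times\Delta^+$. The endpoints are gauge equivalent, so the path closes up to a family over $Z\times S^1$. Its class is the odd Chern character of $v$. This is the pullback of the Bott class under the Gauss map, so it is nonzero and of top degree.

The connection $\nabla^{1/2}$ is the spinor connection of $Z$, and $\nabla^t$ has $4t(1-t)$ times its curvature. So $\nabla^t$ is admissible on $Z$. For $t\le\frac12$, it is also an admissible boundary connection for the trivial flat bundle $W\times\Delta^+$. For $t\ge\frac12$, conjugation by $v$ turns it into $d-(1-t)c(\nu)c(\II\,\cdot)$, which is an admissible boundary connection for $W\times\Delta^-$.

On a Riemannian product, take exterior tensor products. The classes multiply, while $\Sc$ and $\sum T_a^2$ both add. The same holds when one factor has a boundary. For a finite covering, take direct images. Admissibility is a pointwise condition preserved by direct sums, and the transfer is injective in top degree.
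\end{proof}

\subsection{Symmetric spaces}
We use the standard structure theory in \cite{He}. Write $N=G/K$, where $G$ is compact, semisimple and simply connected, and $K=G^\sigma$ is the connected fixed group of an involution $\sigma$. The metric comes from an $\mathrm{Ad}$- and $\sigma$-invariant inner product on $\mathfrak g=\fk\oplus\fp$. If $\xi_a$ is an orthonormal basis of $\fk$, then $\cR=\sum\alpha_a\otimes\alpha_a$ with $\alpha_a(v,v')=\inner{[v,v'],\xi_a}$. For a representation $\pi$ of $\fk$, the canonical connection has curvature $-\sum\alpha_a\otimes\pi(\xi_a)$.

Let $S$ be a maximal torus of $K$. Its centralizer in $G$ is a maximal torus, with Lie algebra $\ft=\fs\oplus\fa$ where $\fa\subset\fp$. Put $r=\dim\fa$. Define positivity by an element of $\fs$ that is regular for $G$. The positive roots of $G$ restrict on $\fs$ to the positive roots of $K$ together with the positive weights of $\fp$, counted with multiplicity. Let $P$ be the list of the latter, so that $2|P|+r=\dim N$.

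Let $\rho$, $\rho_K$, $\rho_\fp$ be the half-sums of these three lists. Let $\Delta_G$, $\Delta_K$, $\Delta_\fp$ be the corresponding products $\prod(e^{\beta/2}-e^{-\beta/2})$. The weight $\rho$ vanishes on $\fa$, and on $\fs$ we have $\rho=\rho_K+\rho_\fp$ and $\Delta_G=\Delta_K\Delta_\fp$. The Casimir operator of $\fk$ acts on the spin module of $\fp$ by the scalar $\Sc_g/8$, and $\rho_\fp$ is a highest weight of this module. This gives Parthasarathy's formula \cite{Pa}:
\begin{equation}\label{eq:partha}
\Sc_g/8=|\rho|^2-|\rho_K|^2 .
\end{equation}

The involution $\sigma$ permutes the fundamental weights $\omega_l$ of $G$. Write their index set as $I_0\sqcup I_1\sqcup\sigma I_1$, where $I_0$ is the set of fixed indices. Then $|I_1|=r$ and $|I_0|+|I_1|=\dim\fs$. Let $(\pi_l,V_l)$ be the fundamental representations, and let $\chi_l$ be their characters, regarded as functions on $\ft$.

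\begin{proof}[Proof of Theorem \ref{thm:symmetric}]
\textbf{Step 1: a factorization.} The Jacobian determinant of all the $\chi_l$ is anti-invariant under the Weyl group, and its highest term is a nonzero multiple of $e^\rho$. So it is a nonzero multiple of $\Delta_G$, as in \cite{St}.

Replace each pair $\chi_l,\chi_{\sigma l}$ by its sum and difference. At points of $\fs$, a $\sigma$-even function has zero derivative along $\fa$, and a $\sigma$-odd function has zero derivative along $\fs$. So the Jacobian matrix is block diagonal there. Let $x_m$ and $y_m$ be linear coordinates on $\fs$ and $\fa$, and define functions on $\fs$ by
\[
J_0=\det\Big(\frac{\partial\chi_l}{\partial x_m}\Big)_{l\in I_0\cup I_1},\qquad J_1=\det\Big(\frac{\partial\chi_l}{\partial y_m}\Big)_{l\in I_1}.
\]
Then
\begin{equation}\label{eq:factor}
J_0J_1=\kappa\,\Delta_K\Delta_\fp\qquad\text{with a constant }\kappa\neq0 .
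\end{equation}

The function $J_0$ is anti-invariant under the Weyl group of $K$. Each of its exponents has the form
\begin{equation}\label{eq:mu}
\mu=\sum_{l\in I_0\cup I_1}\mu_l|_\fs,\qquad\mu_l\text{ a weight of }V_l .
\end{equation}
By the Weyl character formula,
\[
J_0/\Delta_K=\sum_\mu m_\mu\operatorname{char}W_\mu .
\]
Here $\mu$ runs over the strictly $K$-dominant exponents of $J_0$, and $(\pi_\mu,W_\mu)$ is the irreducible representation of $\fk$ with highest weight $\mu-\rho_K$. This weight differs from $\rho_\fp$ by $\mu-\rho$, which is a character of $S$. So $W_\mu$ defines a spinorial bundle on $N$, again written $W_\mu$. We give it the canonical connection.

\textbf{Step 2: the families.} For $l\in I_1$, consider on $G\times_KV_l$ the invariant connections
\[
\nabla^t_v=\nabla^{\rm can}_v+t\,\pi_l(v),\qquad v\in\fp,\quad-1\le t\le1 .
\]
Their curvature is $(1-t^2)$ times the canonical curvature. The parallel sections for $t=1$ are $g\mapsto\pi_l(g)^{-1}z$, and those for $t=-1$ are $g\mapsto\pi_l(\sigma g)^{-1}z$, with $z\in V_l$. The gauge transformation $[g,z]\mapsto[g,\pi_l(g^{-1}\sigma(g))z]$ identifies these two connections and commutes with the left action of $K$.

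Reparametrize the path to be constant near its ends, and glue. We obtain a $K$-equivariant bundle $\mathbf E_l$ with invariant connection over $N\times S^1$. Put
\[
\mathbf E_\mu=W_\mu\otimes\bigotimes_{l\in I_1}\mathbf E_l\qquad\text{over }N\times T^r .
\]

\textbf{Step 3: admissibility.} A member of $\mathbf E_\mu$ has curvature $\sum\alpha_a\otimes T_a$, where
\[
-T_a=\pi_\mu(\xi_a)+\sum_{l\in I_1}(1-t_l^2)\,\pi_l(\xi_a).
\]
For a fixed vector $z$, the sum $\sum_a|T_az|^2$ is a convex function of $(1-t_l^2)_l\in[0,1]^r$. So it suffices to bound it at the vertices of this cube. There $-\sum T_a^2$ is the Casimir operator of $W_\mu\otimes\bigotimes_{l\in L}V_l$ for some $L\subset I_1$.

Every highest weight of this tensor product has the form $\mu-\rho_K+\mu'$, where $\mu'=\sum_{l\in L}\mu'_l|_\fs$ and $\mu'_l$ is a weight of $V_l$. The corresponding Casimir eigenvalue is $|\mu+\mu'|^2-|\rho_K|^2$. Now $\mu'_l$ has the same restriction to $\fs$ as $\sigma\mu_l'$, which is a weight of $V_{\sigma l}$. By \eqref{eq:mu}, $\mu+\mu'$ is therefore the restriction of a weight of $\bigotimes_{l\in I'}V_l$, where $I'=I_0\sqcup I_1\sqcup\sigma L$. No fundamental representation occurs twice in this product, so
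\[
|\mu+\mu'|\le\Big|\sum_{l\in I'}\omega_l\Big|\le|\rho| .
\]
The last inequality holds because $\rho$ is the sum of all the $\omega_l$ and $\inner{\omega_l,\omega_{l'}}\ge0$. By \eqref{eq:partha}, every member is admissible.

\textbf{Step 4: the class.} We work in $S$-equivariant cohomology, using the Cartan model \cite[Chapter 7]{BGV}. Its normalization rescales each degree by a nonzero constant, which is harmless here. Put
\[
\Theta=\sum_\mu m_\mu\int_{T^r}\ch_S\mathbf E_\mu=\pm\Big(\sum_\mu m_\mu\ch_SW_\mu\Big)\prod_{l\in I_1}\int_{S^1}\ch_S\mathbf E_l .
\]

We restrict $\Theta$ to the fixed set $N^S$. If $S$ fixes $gK$, then $g^{-1}Sg$ is a maximal torus of $K$, so we may choose $g$ to normalize $S$. The component of $N^S$ through $gK$ is then the flat torus $\{g\exp(y)K:y\in\fa\}$. Trivialize all homogeneous bundles locally along it by $g\exp y$. In this trivialization the canonical connection is $d$, we have $\nabla^t=d+t\,\pi_l(dy)$, and $x\in\fs$ acts on the fibers through $x'=\mathrm{Ad}(g^{-1})x\in\fs$.

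Hence $\ch_SW_\mu$ restricts to $\operatorname{char}W_\mu(x')$. The curvature of $\mathbf E_l$ restricts to $dt\wedge\pi_l(dy)$. So $\int_{S^1}\ch_S\mathbf E_l$ restricts to a fixed nonzero multiple of
\[
\operatorname{tr}\big(e^{\pi_l(x')}\pi_l(dy)\big)=\sum_m\frac{\partial\chi_l}{\partial y_m}(x')\,dy_m .
\]
By \eqref{eq:factor}, the restriction of $\Theta$ is
\begin{equation}\label{eq:restrict}
\kappa'\,\Delta_\fp(x')\,dy_1\wedge\dots\wedge dy_r,
\end{equation}
where $\kappa'\neq0$ does not depend on $g$. The lowest term of $\Delta_\fp$ is a nonzero multiple of $\prod_{\beta\in P}\beta$. So \eqref{eq:restrict} begins in total degree $2|P|+r=\dim N$.

Goertsches \cite{Goe} proved that the isotropy action on a symmetric space of compact type with connected $K$ is equivariantly formal. Thus $H_S^*(N)$ is a free $H^*(BS)$-module, and by the localization theorem it injects into $H_S^*(N^S)$. Therefore the components of $\Theta$ of degree less than $\dim N$ vanish.

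Orient each fixed torus and its normal bundle by transporting fixed orientations of $\fa$ and $\fp/\fa$ by $g\exp y$. As $G$ is connected, all these choices induce the same orientation of $N$. The equivariant Euler class of the normal bundle is $\prod_{\beta\in P}\beta(x')$, up to a nonzero constant independent of $g$. We apply the Atiyah--Bott--Berline--Vergne formula to the component of $\Theta$ of degree $\dim N$. By \eqref{eq:restrict}, its integral is a nonzero constant times the sum of the volumes of the fixed tori. It is therefore nonzero.

Setting $x=0$ shows that $\sum m_\mu\int_{T^r}\ch\mathbf E_\mu$ is a nonzero class of top degree.
\end{proof}

\section{Scalar-mean curvature comparison}\label{sec:proof}
\begin{proof}[Proof of Theorem \ref{thm:main}]
If $\Sigma=\emptyset$, delete an interior point of $X$. The resulting singularity is negligible, and the conclusions extend over it by continuity.

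We first find admissible data $(E,\nabla^E,\nabla')$ for which the operator $\cA=D^\partial+b$ of Lemma \ref{lem:estimate} has nonzero kernel. On $Y$, this operator is a sum of copies, up to sign, of the Dirac operator on $S_Y\otimes F^*(E|_Z,\nabla')$. In case (i), take $E=S_M$ and $\nabla'=\nabla^\partial$. The resulting bundle contains $S_Y\otimes S_Y\cong\operatorname{End}S_Y$, in which the identity is parallel. In cases (ii) and (iii), apply Proposition \ref{prop:detect}(b) and Lemma \ref{lem:kernel}.

By \eqref{eq:hyp} and Lemma \ref{lem:estimate}, we have $\cK\ge0$ and $b+H_{\hat g}/2\ge0$. Theorem \ref{thm:parallel} gives a nowhere vanishing parallel section $\psi$ annihilated by both endomorphisms. By Lemma \ref{lem:estimate} again, both inequalities in \eqref{eq:hyp} are equalities, and
\begin{equation}\label{eq:equality}
\Sc_{\hat g}=(2\Lambda F^*\Sc_g)^{1/2}.
\end{equation}

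If $g$ is flat, then $E$ is flat. The identity $\sum_ic(e_i)R^{\cS}(e_i,v)\psi=0$ then reads $c(\Ric_{\hat g}(v))\psi=0$. This proves (II).

For (I), put $h=\norm{dF}=\max_i\mu_i$. The hypothesis and \eqref{eq:equality} give $\Sc_{\hat g}=h^2F^*\Sc_g$ and
\[
\sum_{i<j}(h^4-\mu_i^2\mu_j^2)\sec(\bar e_i,\bar e_j)=0 .
\]
Since $\Ric_g>0$, for every $i$ there is a $j$ with $\sec(\bar e_i,\bar e_j)>0$. Hence $\mu_i=h$ for all $i$, and $F^*g=h^2\hat g$. The degree assumption shows that $h\not\equiv0$.

We claim that $h$ has no zeros. Let $B$ be the pullback of the Schouten tensor of $g$ minus the Schouten tensor of $\hat g$. It is smooth on all of $X$. On $\{h>0\}$ put $\phi=1/h$ and $\lambda=|\nabla\phi|^2/(2\phi)$. The conformal transformation law for the Schouten tensor gives
\[
\nabla^2\phi=\lambda\hat g+\phi B,\qquad\text{and hence}\qquad d\lambda=B(\nabla\phi,\cdot).
\]
So along any path in $\{h>0\}$, the triple $(\phi,\nabla\phi,\lambda)$ solves a linear differential equation whose coefficients are locally bounded on $X$. Thus $\phi$ cannot blow up at a point of $X$. This proves the claim.

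Put $v=h^{(n-2)/2}>0$. We know that $\Sc_{\hat g}=h^2F^*\Sc_g$ and $H_{\hat g}=hF_\partial^*H_g$. By the conformal transformation laws, these equalities say that $\Delta v=0$ and $\partial_\nu v=0$. Testing with $\chi^2/v$ gives
\[
\int\chi^2|\nabla\log v|^2\le4\int|\nabla\chi|^2 .
\]
By Lemma \ref{lem:cutoff}(a), $v$ is constant. Finally, a proper local diffeomorphism to a connected manifold is a covering map.
\end{proof}

\section{Applications and sharpness}\label{sec:appl}
\subsection{Closed manifolds}
\begin{proof}[Proof of Theorem \ref{thm:closed}]
By Proposition \ref{prop:detect}(a) and Lemma \ref{lem:kernel}, there is a nonzero harmonic section of $S_X\otimes F^*E$ for some admissible $E$. By \eqref{eq:K}, it is parallel and annihilated by $\cK$. This gives the asserted equality and \eqref{eq:equality}. The proof of (I) now applies with $\chi\equiv1$.
\end{proof}

\begin{corollary}
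Let $(N,g)$ be a compact symmetric space, for example a compact connected Lie group with a bi-invariant metric. Let $\hat g$ be a metric on $N$ with $\hat g\ge g$ on $\wedge^2TN$ and $\Sc_{\hat g}\ge\Sc_g$. Then $\Sc_{\hat g}=\Sc_g$. If moreover $N$ is of compact type, $\dim N\ge3$ and $\hat g\ge g$, then $\hat g=g$.
\end{corollary}
\begin{proof}
The identity is a spin map. Apply Theorem \ref{thm:closed} to it, on the orientation cover if necessary. In the last case, $\hat g$ is a constant multiple of $g$ with the same positive scalar curvature.
\end{proof}

\subsection{The exponent is optimal}
Bi--Zhu \cite{BZ} observed that metrics of the form $dr^2+r^{4/n}g_0$ point to $3-2/n$ as a natural threshold. The Schwarzschild metric of negative mass has this form asymptotically.

\begin{proposition}\label{prop:sharp}
Let $n\ge3$ and $\varepsilon>0$. Theorem \ref{thm:main} becomes false if negligibility is replaced by the assumption that $\overline X$ is compact and $\vol U_r(\Sigma)\le\varepsilon r^{3-2/n}$ for all small $r$.
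\end{proposition}
\begin{proof}
On $X=\{1<|x|\le2\}\subset\R^n$ take the scalar-flat metric $v^{4/(n-2)}g_{\R^n}$, where $v=1-|x|^{2-n}$. Its completion adds one point. The distance $r$ to this point is comparable to $(|x|-1)^{n/(n-2)}$. The coordinate spheres have area comparable to $r^{2(n-1)/n}$. So $\vol U_r(\Sigma)\le Cr^{3-2/n}$. Scaling lengths by $t$ multiplies $C$ by $t^{n-3+2/n}$, so $C$ can be made smaller than $\varepsilon$.

Before scaling, the boundary is a round sphere of radius $R=2v(2)^{2/(n-2)}$, with mean curvature
\[
\frac{n-1}R\Big(1+\frac4{n-2}\cdot\frac{v'(2)}{v(2)}\Big)>\frac{n-1}R .
\]
The map $x\mapsto Rx/2$ into the Euclidean ball of radius $R$ satisfies (i) and \eqref{eq:hyp}, and the second inequality in \eqref{eq:hyp} is strict. Scaling both metrics preserves this.
\end{proof}

This example is not an $L^\infty$-metric. We do not determine the threshold within that smaller class, a question raised in \cite{KWW} for the positive mass theorem.

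\begin{remark}\label{rem:open}
Let $N$ be closed, connected and oriented, with nonnegative curvature operator and positive Ricci curvature. By \cite{GM}, each de Rham factor of its universal cover is symmetric, or has the real cohomology of a sphere or of a complex projective space. Hence $N\in\cN$ unless some factor is an odd-dimensional real cohomology sphere that is neither symmetric nor a convex hypersurface.

This case also stands in the way of deleting (i)--(iii) from Theorem \ref{thm:main}. Scale a metric of positive curvature operator on an odd-dimensional sphere so that $\cR\ge1$. The cone over it then has nonnegative curvature operator and convex boundary. Applied to such cones, a theorem without (i)--(iii) would show that all these metrics are extremal for $1$-Lipschitz spin maps of any nonzero degree. We have neither proved nor disproved that statement.
\end{remark}

\begin{thebibliography}{99}
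\bibitem{Ba} C. B\"ar, \emph{Dirac eigenvalues and the hyperspherical radius}, arXiv preprint, 2024.
\bibitem{BB} C. B\"ar and W. Ballmann, \emph{Boundary value problems for elliptic differential operators of first order}, Surv. Differ. Geom. 17 (2012).
\bibitem{BGV} N. Berline, E. Getzler and M. Vergne, \emph{Heat kernels and Dirac operators}, Springer, 1992.
\bibitem{BZ} Y. Bi and J. Zhu, \emph{Positive scalar curvature obstructions via singular dimension descent}, arXiv:2606.20528.
\bibitem{CGH} D. Calderbank, P. Gauduchon and M. Herzlich, \emph{Refined Kato inequalities and conformal weights in Riemannian geometry}, J. Funct. Anal. 173 (2000).
\bibitem{CHSS} S. Cecchini, B. Hanke, T. Schick and L. Sch\"onlinner, \emph{Abstract cone operators and Lipschitz rigidity for scalar curvature on singular manifolds}, arXiv:2505.14054.
\bibitem{CZ} S. Cecchini and R. Zeidler, \emph{Scalar and mean curvature comparison via the Dirac operator}, Geom. Topol. 28 (2024).
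\bibitem{FSS} G. Frenck, T. Schick and L. Sch\"onlinner, \emph{Scalar curvature rigidity for products of convex hypersurfaces and even dimensional manifolds}, arXiv:2607.09472.
\bibitem{GM} S. Gallot and D. Meyer, \emph{Op\'erateur de courbure et laplacien des formes diff\'erentielles d'une vari\'et\'e riemannienne}, J. Math. Pures Appl. 54 (1975).
\bibitem{Goe} O. Goertsches, \emph{The equivariant cohomology of isotropy actions on symmetric spaces}, Doc. Math. 17 (2012); arXiv:1009.4079.
\bibitem{Go} S. Goette, \emph{Vafa--Witten estimates for compact symmetric spaces}, Comm. Math. Phys. 271 (2007).
\bibitem{GS} S. Goette and U. Semmelmann, \emph{Scalar curvature estimates for compact symmetric spaces}, Differential Geom. Appl. 16 (2002).
\bibitem{Gr} M. Gromov, \emph{A dozen problems, questions and conjectures about positive scalar curvature}, arXiv:1710.05946.
\bibitem{He} S. Helgason, \emph{Differential geometry, Lie groups, and symmetric spaces}, Academic Press, 1978.
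\bibitem{Ho} L. Hodgkin, \emph{On the K-theory of Lie groups}, Topology 6 (1967).
\bibitem{JW} M. Jovanovic and J. Wang, \emph{A scalar-mean curvature comparison theorem for manifolds with iterated conical singularities}, arXiv preprint, June 2025.
\bibitem{KWW} M. Khuri, Jian Wang and Jinmin Wang, \emph{Riemannian positive mass theorem in all dimensions in the presence of low-codimension singularities}, arXiv:2606.23529.
\bibitem{LSW} Y. Li, G. Su and X. Wang, \emph{Spectral flow, Llarull's rigidity theorem in odd dimensions and its generalization}, Sci. China Math. 67 (2024).
\bibitem{Li} M. Listing, \emph{Scalar curvature on compact symmetric spaces}, arXiv:1007.1832.
\bibitem{Ll} M. Llarull, \emph{Sharp estimates and the Dirac operator}, Math. Ann. 310 (1998).
\bibitem{LZ} S. Lockman and R. Zeidler, \emph{Scalar curvature rigidity for products of convex hypersurfaces}, arXiv:2606.15710.
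\bibitem{Lo} J. Lott, \emph{Index theory for scalar curvature on manifolds with boundary}, Proc. Amer. Math. Soc. 149 (2021).
\bibitem{Mi} H. Minami, \emph{K-groups of symmetric spaces I}, Osaka J. Math. 12 (1975).
\bibitem{Pa} R. Parthasarathy, \emph{Dirac operator and the discrete series}, Ann. of Math. 96 (1972).
\bibitem{Sch} L. Sch\"onlinner, \emph{Lipschitz rigidity for scalar curvature on singular manifolds in odd dimensions}, arXiv:2605.00151.
\bibitem{St} R. Steinberg, \emph{Regular elements of semisimple algebraic groups}, Publ. Math. IH\'ES 25 (1965).
\bibitem{SD} Y. Sun and X. Dai, \emph{Gromov rigidity of bi-invariant metrics on Lie groups and homogeneous spaces}, arXiv:2005.00161.
\bibitem{WWX} Jian Wang, Jinmin Wang and Z. Xie, \emph{$L^\infty$-metrics on tori and Schoen's conjecture}, arXiv:2606.21325.
\end{thebibliography}
\end{document}
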